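\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Borg-Levinson problem for multi-velocity systems]{Local data Borg-Levinson inverse spectral problem for multi-velocity systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse spectral problem for self-adjoint systems of coupled wave operators whose components propagate in different Riemannian metrics on a compact manifold of dimension $n\geq2$. The data are the eigenvalues and the restrictions of the eigenfunctions to an arbitrary open set. For two velocities, we prove that these data determine the manifold, both metrics and all lower order terms, up to one diffeomorphism and a unitary gauge. We assume only that the metrics do not agree on a tangent hyperplane and that the principal symbol of the coupling has no zero of infinite order. Neither assumption can be omitted. The theorem extends to $2n-1$ separated velocities and to finite time measurements. No convexity, non-trapping or analyticity is required. The Boundary Control method is not available here, since waves and unique continuation travel at different speeds. We replace it by a study of the support of the transformation operator.
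\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}
Let $M$ be a compact connected manifold of dimension $n\geq2$, with or without boundary, and let $M^\circ$ be its interior. All manifolds and coefficients are smooth. A \emph{multi-velocity system} on $M$ consists of
\begin{itemize}
\item Riemannian metrics $g_1,\dots,g_N$, $N\geq2$, with dual forms $p_a(x,\xi)=|\xi|^2_{g_a}$;
\item an orthogonal sum $E=E_1\oplus\dots\oplus E_N$ of Euclidean vector bundles of ranks $k_a\geq1$;
\item a second order differential operator $A$ on $E$, symmetric in $L^2(M;E)$, whose principal symbol is $\diag(p_1I,\dots,p_NI)$.
\end{itemize}
We use the volume of $g_1$ to define $L^2(M;E)$. Hermitian bundles are included by regarding them as real bundles. In local frames the equation $(\p_t^2+A)u=0$ reads
$$\p_t^2u_a-\Delta_{g_a}u_a+\sum_{b=1}^NB_{ab}(x,\p_x)u_b=0,\quad a=1,\dots,N,$$
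where the $B_{ab}$ have order at most one. The blocks $A_{ab}=B_{ab}$, $a\neq b$, form the \emph{coupling}.

With the Dirichlet boundary condition, $A$ has eigenvalues $\lambda_1\leq\lambda_2\leq\dots$ and an orthonormal basis of eigenfunctions $\phi_k$. For a non-empty open set $U\subset M^\circ$ we put
$$\mathrm{SD}(A,U):=\{(\lambda_k,{\phi_k}_{|U}):\ k\geq1\}.$$
Let $\tilde A$ be a second system, on a manifold $\tilde M$. We suppose that $U$ is also an open subset of $\tilde M^\circ$ and that $E_a=\tilde E_a$ over $U$, with the same $L^2$ product. Equality of the data means equality for some choice of the two bases. We call $A$ and $\tilde A$ \emph{equivalent} if there are a diffeomorphism $\Psi:M^\circ\to\tilde M^\circ$ and a bundle isometry $G$ covering $\Psi$, both equal to the identity over $U$, such that
$$\Psi^*\tilde g_a=g_a,\qquad GE_a=\tilde E_a,\qquad \tilde AG=GA.$$

Our first assumption concerns the velocities of $A$.
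\begin{itemize}
\item[(V)] At each $x\in M^\circ$ one of the following holds.
\begin{itemize}
\item[(V1)] $N=2$, and there is no hyperplane of $T_xM$ on which $g_1=g_2$.
\item[(V2)] $p_1<\dots<p_N$ on $T^*_xM\setminus0$, and the forms $p_2,p_4,p_6,\dots$ span a space of dimension less than $n$.
\end{itemize}
\end{itemize}
Condition (V1) holds whenever $g_1-g_2$ is definite or has rank at least three, so the two light cones may cross. The second part of (V2) is automatic when $N\leq2n-1$, and for any $N$ when the metrics are conformal. Our second assumption says that the system does not fall apart.
\begin{itemize}
\item[(C)] For some $m\in\{0,1\}$, all the blocks $A_{ab}$ and $\tilde A_{ab}$, $a\neq b$, have order at most $m$. Moreover, for each $x\in M^\circ$ the following graph on $\{1,\dots,N\}$ is connected: $a$ is joined to $b$ when the symbol of order $m$ of $A_{ab}$ does not vanish to infinite order at $x$.
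\end{itemize}
For $m=1$ no condition is placed on $\tilde A$. The case $m=0$ is that of coupling by a matrix potential.

\begin{Thm}\label{t1}
Assume (V) and (C). If $\mathrm{SD}(A,U)=\mathrm{SD}(\tilde A,U)$, then $A$ and $\tilde A$ are equivalent.
\end{Thm}

The same conclusion follows from the boundary spectral data $(\lambda_k,{\p_\nu\phi_k}_{|\gamma})$ on any non-empty open set $\gamma\subset\p M$, provided the two systems are known to coincide near $\gamma$; see Section \ref{s4}.

There is also a version in the time domain. For $f\in\mathcal C_0^\infty((0,T)\times U;E)$, let $u^f$ solve $(\p_t^2+A)u=f$ with vanishing initial and boundary values, and set $\Lambda(A,U,T)f=u^f_{|(0,T)\times U}$. Throughout, distances on $M$ refer to a fixed metric $g$ with $g\geq g_a$ for all $a$, and similarly on $\tilde M$.

\begin{Thm}\label{t2}
Assume (V) and (C), and let $T>2\dist(x,U)$ for all $x\in M$ and all $x\in\tilde M$. If $\Lambda(A,U,T)=\Lambda(\tilde A,U,T)$, then $A$ and $\tilde A$ are equivalent.
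\end{Thm}

Some form of (C) is clearly needed. If $N=2$ and the coupling vanishes on a ball disjoint from $U$, then one component can be moved by a diffeomorphism of that ball without changing the data. The role of (V) is less evident.

\begin{Thm}\label{t3}
On the torus $\mathbb T^n$ there are two non-equivalent systems with $N=2$ that satisfy (C) and have the same spectral data on a non-empty open set. Their metrics $g_1$ and $g_2$ agree on the hyperplanes tangent to the tori $\{x_1=\mathrm{const}\}$.
\end{Thm}

\subsection{Previous literature}
The multidimensional Borg-Levinson theorem is due to Nachman, Sylvester and Uhlmann \cite{NSU}. For unknown metrics and local data, the problem was solved by the Boundary Control method of Belishev \cite{B} and Belishev and Kurylev \cite{BK}, together with Tataru's unique continuation theorem \cite{T}; see \cite{KKL}. Kian, Morancey and Oksanen \cite{KMO} adapted the method to bounded potentials. It also covers systems with a single velocity, such as connection Laplacians \cite{KOP} and Maxwell's equations with scalar impedance \cite{KLS}.

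As stressed in \cite[Section 2]{KMO}, the method depends on the equality of two speeds: that of the waves and that of unique continuation. For a multi-velocity system the first is the fastest velocity, while the second is only known to be at least the slowest one \cite{EINT,HLLO}. The resulting difficulties are discussed in \cite{BL,CHKU}. In one dimension the problem for two velocities is in fact underdetermined \cite{BBI,RS}. In higher dimensions, Belishev \cite{B2} treated a system of Lam\'e type in which the two modes decouple. Microlocal methods follow each mode separately and lead to problems of lens rigidity, which are solved under geometric assumptions such as a convex foliation \cite{SUV}; see also \cite{Y}.

Recent preprints settle the smooth anisotropic Calder\'on problem with local data \cite{O1} and the full data problem of isotropic elasticity \cite{O2,DDDZ}. At a fixed frequency, those equations involve one conformal structure. Ours involve several unrelated ones. To our knowledge, Theorem \ref{t1} is the first uniqueness result for coupled systems with several unknown metrics that needs no assumption on the geodesics. We do not treat non-diagonal principal symbols or boundary determination, and we do not know whether the restriction on $N$ in (V2) is necessary.

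We borrow several classical ideas. Transformation operators go back to the one-dimensional theory \cite{GL}. The use of exterior normals to a support follows \cite[Sections 8.5--8.6]{H}. The comparison arguments are those of viscosity solutions, and the final iteration is De Giorgi's.

\subsection{Outline}
The data define a unitary operator $J$ intertwining $A$ and $\tilde A$, and we must show that $J$ is local. Section 2 gives a constraint on the normals to the support of its kernel. Section 3 extends the region where $J$ is local. Near the edge of this region, let $r$ be the distance over which $J$ spreads supports and let $\delta$ be the difference between the metrics of the two systems. We show that $r$ is small compared with the depth, that $r\lesssim\delta$, and that $\delta\lesssim r^{3/2}$. This forces $r=0$. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections 4, 5 and 6. The appendix concerns the classical results stated in Section 2.1.

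\section{Finite speed of propagation and unique continuation}

\subsection{The two speeds}
We use the theorem of Tataru \cite{T}, as extended to systems with diagonal principal part by Eller, Isakov, Nakamura and Tataru \cite{EINT}, in the following form.

\begin{Thm}\label{uc}
Let $u$ be a smooth solution of $(\p_t^2+A)u=0$ near $P\in\supp u\cap(\R\times M^\circ)$. If the restriction to $\supp u$ of a real $\mathcal C^{1,1}$ function $\Phi$ has a local maximum at $P$, then $(\p_t\Phi)^2=p_a(x,\p_x\Phi)$ at $P$ for some $a$.
\end{Thm}

\begin{lem}\label{speeds}
(i) There is $c_+>0$ such that $\cos(t\sqrt A)f$ is supported within distance $c_+|t|$ of $\supp f$.

(ii) Let $u$ be a finite energy solution of $(\p_t^2+A)u=0$ in $(-\tau,\tau)\times M^\circ$ which vanishes in $(-\tau,\tau)\times O$, with $O$ open. Then $u=0$ in the open set $\{|t|+\dist(x,O)<\tau\}$.
\end{lem}

We will often use the following elementary remark. Let $Z_k$ and $Z$ be closed sets. Suppose that all limit points of sequences $P_k\in Z_k$ lie in $Z$, and that $P$ is the limit of one such sequence.
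\begin{itemize}
\item[(L)] If $\Phi$ has a strict local maximum on $Z$ at $P$, then $\Phi$ has local maxima on $Z_k$ at points tending to $P$.
\end{itemize}
Any local maximum can be made strict, without changing $d\Phi(P)$, by subtracting $|\cdot-P|^2$.

\subsection{The transformation operator}
A \emph{transformation operator} is a unitary map $J:L^2(M;E)\to L^2(\tilde M;\tilde E)$ such that
\begin{equation}\label{J}
JA=\tilde AJ,\qquad Ju=u\ \textrm{ in }U\textrm{ for all }u.
\end{equation}
If the spectral data agree, then $\phi_k\mapsto\tilde\phi_k$ defines such an operator. We fix $J$ until the end of Section 4. It preserves the domains of all powers of the operators. Hence $J$ and $J^{-1}$ map test functions to sections that are smooth up to the boundary and vanish on it.

Let $\G\subset M^\circ$ be the open set where $J$ is local. By this we mean that, near each point of $\G$, there are a local diffeomorphism $\Psi$ into $\tilde M^\circ$ and a bundle isomorphism $G$ covering it, with $GE_a=\tilde E_a$ and
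\begin{equation}\label{loc}
(Ju)(\Psi(y))=G(y)u(y)\quad\textrm{for all }u.
\end{equation}
Thus $U\subset\G$. Since test functions separate points, $\Psi$ and $G$ are unique, they are defined on all of $\G$, and $\Psi$ is injective. From \eqref{J} we get $\tilde AG=GA$ on $\G$, so $\Psi^*\tilde g_a=g_a$. The identity $JJ^*=I$ then shows that $G$ is an isometry.

Let $\W\subset\R\times\tilde M^\circ\times M^\circ$ be the support of the distribution kernel of
$$\cos(t\sqrt{\tilde A})J=J\cos(t\sqrt A),$$
and put $S=\{(x,y):\ (0,x,y)\in\W\}$. This closed set contains the support of the kernel of $J$. Passing to adjoints replaces $J$ by $J^{-1}$ and exchanges $x$ and $y$.

\begin{lem}\label{dist}
For $(x,y)\in S$ and $z\in\G$ we have
$$C^{-1}\dist(y,z)\leq\dist(x,\Psi(z))\leq C\dist(y,z).$$
\end{lem}
\begin{proof}
Suppose that $\dist(y,z)<\tau<\dist(x,\Psi(z))/c_+$, with $c_+$ valid for both systems. If $f$ is a test function supported close to $x$, then $\cos(t\sqrt{\tilde A})f$ vanishes near $\Psi(z)$ for $|t|<\tau$. By \eqref{loc}, the wave $J^{-1}\cos(t\sqrt{\tilde A})f$ vanishes near $z$ for $|t|<\tau$. By Lemma \ref{speeds}, it vanishes in a neighborhood of $(0,y)$ independent of $f$. Thus $(x,y)\notin S$. The other inequality is symmetric.
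\end{proof}

\begin{lem}\label{normal}
If a real $\mathcal C^{1,1}$ function $\Phi$ has a local maximum on $S$ at $(x,y)$, then there are $a,b$ such that
$$\tilde p_b(x,\p_x\Phi)=p_a(y,\p_y\Phi).$$
\end{lem}
\begin{proof}
Suppose first that a function $\Phi(t,x,y)$ has a strict local maximum on $\W$ at $(t_0,x_0,y_0)$. Choose test functions $f_k$, supported within $1/k$ of $y_0$, such that the support $Z_k$ of $\cos(t\sqrt{\tilde A})Jf_k$ comes within $1/k$ of $(t_0,x_0)$. All limit points of these sets lie in $\{(t,x):(t,x,y_0)\in\W\}$. Applying (L) and Theorem \ref{uc} to $\Phi(\cdot,\cdot,y_0)$, we get $(\p_t\Phi)^2=\tilde p_b(x_0,\p_x\Phi)$ for some $b$. By symmetry, $(\p_t\Phi)^2=p_a(y_0,\p_y\Phi)$ for some $a$.

Now let $\Phi(x,y)$ have a strict local maximum on $S$ at $(x_0,y_0)$. Then $\Phi-t^2/\epsilon$ has local maxima on $\W$ at points tending to $(0,x_0,y_0)$ as $\epsilon\to0$. We apply the first step at these points and pass to the limit.
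\end{proof}

\section{Local recovery of the system}

From now on (V) and (C) are in force. This section is devoted to the following result.

\begin{Thm}\label{local}
Let $B\subset\G$ be a coordinate ball with $\overline B\subset M^\circ$. Then $\p B\subset\G$.
\end{Thm}

\subsection{Choice of coordinates and frames}
Fix a point of $\p B$ and take it as the origin of the coordinates $y$. Let $d$ be the signed Euclidean distance to $\p B$, negative in $B$. We may assume that $\nabla d(0)=\nu:=(0,\dots,0,1)$. Choose an orthonormal frame $(e_i)$ of $E$ adapted to the splitting, and a cutoff $\chi$ equal to $1$ near $0$.

The map $\Psi$ is Lipschitz on $B$, so it extends continuously to $\overline B$. The smooth sections $J(\chi e_i)$ equal $Ge_i$ at $\Psi(y)$ for $y\in B$ near $0$. They are therefore orthonormal at $\Psi(0)$, and so $\Psi(0)\in\tilde M^\circ$. For $e_i\in E_a$, let $\tilde e_i$ be the component of $J(\chi e_i)$ in $\tilde E_a$. This gives a frame of $\tilde E$ near $\Psi(0)$, adapted to the splitting.

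For a scalar function $\varphi$, let $J[\varphi]$ be the matrix with columns $J(\chi\varphi e_i)$ in this frame, and define near $\Psi(0)$
$$x_j=k_1^{-1}\tr J[y_j]_{11},\quad j=1,\dots,n.$$
On $B$ near $0$ we have $x_j\circ\Psi=y_j$. As $\Psi$ is an isometry, the $dx_j$ are independent at $\Psi(0)$. We use the $x_j$ as coordinates on $\tilde M$.

A neighborhood $V$ of $0$ in $\R^n$ is now a subset of both manifolds, and
\begin{gather}
Ju=u\ \textrm{ and }\ \tilde A=A\quad\textrm{in }V\cap\{d<0\},\label{known}\\
J[1]_{aa}=I,\qquad\tr J[y_j]_{11}=k_1x_j\quad\textrm{in }V.\label{gauge}
\end{gather}
The second frame need not be orthonormal. In this section we only use that $J$ is bounded in $L^2$, so this does not matter.

Suppose that $(x,y)\in S$ and that one of $x,y$ is close to $0$. Apply Lemma \ref{dist} with $z$ tending to the nearest point of $\overline B$. We find that both points lie in $V$ and that
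\begin{equation}\label{cone}
|x-y|\leq C\min(d_+(x),d_+(y)),\qquad d_+=\max(d,0).
\end{equation}
Put $\psi(y)=d(y)+|y|^2$ and, for $0<s\leq s_0$ with $s_0$ small,
\begin{gather*}
D_s=\{y\in V:\ d(y)>0,\ \psi(y)\leq s\},\qquad\delta(s)=\max_a\sup_{y\in D_s,\ |\xi|=1}|\tilde p_a(y,\xi)-p_a(y,\xi)|,\\
r(s)=\sup\{|x-y|:\ (x,y)\in S,\ x\in D_s\textrm{ or }y\in D_s\}.
\end{gather*}
The sets $D_s$ shrink to $0$ as $s\to0$, and $r$ is non-decreasing. By \eqref{known} and smoothness, $\delta(s)=O(s^k)$ for every $k$. Our goal is to show that $r(s)=0$ for some $s>0$.

\subsection{Exclusion of mode conversions}
The bound \eqref{cone} leaves room for $J$ to turn a fast wave into a slow one. Theorem \ref{t3} shows that this can happen. Under (V) it is ruled out by the next lemma, in which $p_a$ stands for $p_a(0,\cdot)$.

\begin{lem}\label{convex}
Let $Q\subset\{z\in\R^n:\ z_n>-1\}$ be a compact set containing $0$, and let $h(\zeta)=\max_{z\in Q}\zeta\cdot z$. Suppose that for each $\zeta\in\R^n$ there are $a,b$ with
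$$p_a(\zeta+h(\zeta)\nu)=p_b(\zeta).$$
Then $Q=\{0\}$.
\end{lem}
\begin{proof}
For $\zeta\notin\R\nu$ write
\begin{gather*}
P_a(\tau)=p_a(\zeta+\tau\nu)=c_a^2(\tau-\tau_a)^2+\mu_a,\\
Y(\tau)=\tau+h(\zeta+\tau\nu)=\max_{z\in Q}\big(\zeta\cdot z+\tau(1+z_n)\big).
\end{gather*}
Here $c_a>0$ does not depend on $\zeta$. The quadratic form $\zeta\mapsto\mu_a$ is dual to the restriction of $g_a$ to $\{z_n=0\}$. By (V), the $\mu_a$ are therefore pairwise distinct for a dense set of $\zeta$.

The function $Y$ is convex, its slopes lie in a compact subset of $(0,\infty)$, and $Y(\tau)\geq\tau$. The ratio $Y(\tau)/\tau$ tends to $1+h(\nu)$ at $+\infty$ and to $1-h(-\nu)$ at $-\infty$. If $P_a(Y(\tau))=P_a(\tau)$, then either $Y(\tau)=\tau$ or $Y(\tau)+\tau=2\tau_a$, and the latter holds for only one $\tau$. By continuity, for \emph{every} $\tau$,
\begin{equation}\label{alt}
Y(\tau)=\tau,\qquad\textrm{or}\qquad P_a(Y(\tau))=P_b(\tau)\ \textrm{ for some }a\neq b.
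\end{equation}

It suffices to show that $h(\nu)=h(-\nu)=0$. Indeed, then $Q\subset\{z_n=0\}$ and $Y(\tau)=\tau+h(\zeta)$. For some $a,b$ the polynomials $P_a(\tau+h(\zeta))$ and $P_b(\tau)$ agree at infinitely many points, hence everywhere. If the $\mu_a$ are distinct, this gives $a=b$ and $h(\zeta)=0$. So $h=0$ by density.

\emph{Case (V2).} Choose $\zeta\neq0$ orthogonal to $\nu$ for all the forms $p_2,p_4,\dots$. Then $\zeta\notin\R\nu$, and $\tau_e=0$ for even $e$. Suppose that $P_a(Y)=P_b(\tau)$ with $a<b$, where $Y=Y(\tau)$, and pick an even $e\in[a,b]$. Then
$$P_e(Y)\geq P_a(Y)=P_b(\tau)\geq P_e(\tau),$$
and one inequality is strict. Thus $|Y|>|\tau|$. Likewise $a>b$ implies $|Y|<|\tau|$.

So the three alternatives $Y=\tau$, $a<b$ and $a>b$ in \eqref{alt} split $\R$ into disjoint closed sets, and one of them is all of $\R$. The third set does not contain $0$. The second contains no $\tau$ with $Y(\tau)<0$, because $Y\geq\tau$. Hence $Y(\tau)\equiv\tau$ and $h(\pm\nu)=0$.

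\emph{Case (V1).} Choose $\zeta$ with $\mu_1\neq\mu_2$, and suppose that $h(\nu)>0$. For large $\tau$ the second alternative in \eqref{alt} holds. After relabeling we have $c_2>c_1$ and, for large $\tau$,
\begin{equation}\label{branch}
Y(\tau)=\tau_1+c_1^{-1}\big(c_2^2(\tau-\tau_2)^2+\mu_2-\mu_1\big)^{1/2}.
\end{equation}
Convexity gives $\mu_2>\mu_1$. Let $[\sigma,\infty)$ be the largest half-line on which \eqref{branch} holds. The right-hand side has slope $0$ at $\tau_2$, so $\sigma>\tau_2$. Also $Y(\sigma)>\tau_1$.

We claim that $Y(\sigma)=\sigma$. Otherwise, \eqref{alt} and the choice of $\sigma$ give a sequence $\tau\uparrow\sigma$ along which $P_2(Y(\tau))=P_1(\tau)$. Since $Y(\sigma)>\sigma>\tau_2$, we obtain
$$P_1(\sigma)=P_2(Y(\sigma))>P_2(\sigma)=P_1(Y(\sigma)),$$
and so $\sigma<\tau_1$. Near $\sigma$, the function $P_1$ is then strictly decreasing and $P_2\circ Y$ is strictly increasing. They cannot agree along the sequence, and the claim follows.

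Thus $P_2-P_1$ has a zero $\sigma>\max(\tau_1,\tau_2)$. The same argument for $-\zeta$ gives a zero smaller than $\min(\tau_1,\tau_2)$. As $P_2-P_1$ is strictly convex, we get $\mu_2\leq P_2(\tau_1)<P_1(\tau_1)=\mu_1$, a contradiction. Hence $h(\nu)=0$.

Finally, $\tau\mapsto-Y^{-1}(-\tau)$ is also convex, has positive slopes and is at least $\tau$. It satisfies \eqref{alt} for the polynomials of $-\zeta$, and its slope at $+\infty$ is $(1-h(-\nu))^{-1}$. Applying the above argument to these functions, for $\zeta$ and $-\zeta$, gives $h(-\nu)=0$.
\end{proof}

\begin{lem}\label{little}
We have $r(s)=o(s)$ as $s\to0$.
\end{lem}
\begin{proof}
Let $\Sigma\subset\R^n\times\R^n$ be the set of all limits of sequences
$$\epsilon_k^{-1}(x_k-z_k,\,y_k-z_k),\qquad(x_k,y_k)\in S,\quad z_k\in\p B,\quad z_k\to0,\quad\epsilon_k\downarrow0.$$
It is closed. It is invariant under dilations and, as we may move $z_k$ along $\p B$, under the translations $(x,y)\mapsto(x+v,y+v)$ with $v\cdot\nu=0$. By \eqref{cone}, on $\Sigma$ we have $|x-y|\leq C\min((x\cdot\nu)_+,(y\cdot\nu)_+)$. Hence
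$$Q=\{0\}\cup\{z:\ (\nu+z,\nu)\in\Sigma\}$$
is a compact subset of $\{z_n>-1\}$. Let $h$ be its support function.

By (L), Lemma \ref{normal} passes to $\Sigma$, with both $p_a$ and $\tilde p_a$ replaced by $p_a(0,\cdot)$. If $h(\zeta)>0$, then $\zeta\cdot(x-y)-h(\zeta)\,y\cdot\nu$ attains its maximum $0$ on $\Sigma$ at a point with $y=\nu$. This gives $p_b(\zeta)=p_a(\zeta+h(\zeta)\nu)$ for some $a,b$. If $h(\zeta)=0$, the same identity holds with $a=b$. So $Q=\{0\}$ by Lemma \ref{convex}.

If the lemma were false, \eqref{cone} would give $(x_k,y_k)\in S$ with $y_k\to0$, $d(y_k)>0$ and $c\leq|x_k-y_k|/d(y_k)\leq C$. Taking $\epsilon_k=d(y_k)$ and $z_k$ the point of $\p B$ nearest to $y_k$, we would obtain a non-zero element of $Q$.
\end{proof}

\subsection{From the metrics to the support}
Below, $s$ and $\ell$ denote positive numbers with $s+\ell\leq s_0$. Constants do not depend on them.

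\begin{lem}\label{transport}
There are $\kappa,C>0$ such that $r(s+\ell)\leq\kappa\ell$ implies $r(s)\leq C\delta(s+\ell)$.
\end{lem}
\begin{proof}
Choose a basis of unit covectors $\zeta_1,\dots,\zeta_n$ such that, for each $i$, the numbers $p_a(0,\zeta_i)$ are pairwise distinct and $\nu\cdot\p_\xi p_a(0,\zeta_i)\neq0$ for all $a$. These conditions hold on a dense open set. Then
\begin{equation}\label{gap}
|p_a(y,\pm\zeta_i+w)-p_b(y,\zeta_i)|\geq c|w|\quad\textrm{for all }a,b,i,
\end{equation}
provided $y$ and $w$ are small and the direction of $w$ is close to $\nu$.

Put $s'=s+\ell$, $\|z\|=\max_i|\zeta_i\cdot z|$ and
$$\beta_\theta(\sigma)=\theta(\sigma+s')+\kappa\ell^{-1}(\sigma-s)_+^2,\qquad0\leq\theta\leq\kappa.$$
Consider the inequality
\begin{equation}\label{barrier}
\|x-y\|\leq\beta_\theta(\psi(y))\quad\textrm{for all }(x,y)\in S\textrm{ with }y\in D_{s'}.
\end{equation}
It holds for $\theta=\kappa$, since $r(s')\leq\kappa\ell$. Let $\theta$ be the least value for which it holds.

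If $\theta>0$, then equality occurs at some $(x,y)\in S$ with $y\in\overline{D_{s'}}$. We have $d(y)>0$ by \eqref{cone}, and $\psi(y)<s'$ because $\beta_\theta(s')>\kappa\ell$. So for some $\zeta=\pm\zeta_i$ the function $\zeta\cdot(x-y)-\beta_\theta(\psi(y))$ has a local maximum on $S$ at this point. With $\beta'=\beta_\theta'(\psi(y))$, Lemma \ref{normal} gives
$$\tilde p_b(x,\zeta)=p_a(y,\zeta+\beta'\nabla\psi(y))$$
for some $a,b$. Here $\theta\leq\beta'\leq3\kappa$, the vector $\nabla\psi(y)$ is close to $\nu$, and $\|x-y\|=\beta_\theta(\psi(y))\leq2s'\beta'$. For small $\kappa$ and $s_0$, \eqref{gap} yields
$$c\beta'\leq|\tilde p_b(x,\zeta)-p_b(y,\zeta)|\leq Cs'\beta'+\delta(s').$$
Absorbing the first term on the right, we get $\theta\leq C\delta(s')$. This also holds if $\theta=0$.

Now \eqref{barrier} gives $|x-y|\leq C\delta(s')$ when $y\in D_s$. The case $x\in D_s$ follows by exchanging the two systems.
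\end{proof}

By Lemma \ref{little}, we may take $\ell=s$ in Lemma \ref{transport} when $s$ is small. Therefore
\begin{equation}\label{flat}
r(s)=O(s^k)\quad\textrm{for every }k.
\end{equation}

\subsection{From the support to the metrics}
For $\alpha>0$, let $\I^\alpha$ be the set of $f\in\mathcal C^\infty(V)$ which vanish in $\{d\leq0\}$ and have the following property. For each $\alpha'\in(0,\alpha)$ there are $C$ and $L$ such that, for all $s$ and $\ell$,
\begin{equation}\label{ideal}
\sup_{D_s}|f|\leq C\ell^{-L}r(s+\ell)^{\alpha'}.
\end{equation}
This is an ideal of $\mathcal C^\infty(V)$, and $\I^1\I^1\subset\I^2$. A matrix, a symbol or an operator is said to be in $\I^\alpha$ when its coefficients are. In the next two proofs we write $r=r(s+\ell)\leq1$. If $r=0$, it is to be replaced by an arbitrarily small positive number.

\begin{lem}\label{division}
Let $w\in\mathcal C^\infty(V)$ not vanish to infinite order at $0$, and let $s_0$ be small enough, depending on $w$. Suppose that $f\in\mathcal C^\infty(V)$ vanishes in $\{d\leq0\}$ and satisfies the bounds \eqref{ideal} with $\|wf\|_{L^2(D_s)}$ on the left. Then $f$ and all its derivatives are in $\I^\alpha$.
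\end{lem}
\begin{proof}
Fix $j$ such that the derivatives of $w$ of order at most $j$ have no common zero near $0$. Let $y\in D_s$ and $0<h\leq c\ell$. The ball of radius $h$ about $y$ lies in $D_{s+\ell/2}\cup\{d\leq0\}$.

Let $P$ and $W$ be the Taylor polynomials of $f(y+h\,\cdot)$ and $w(y+h\,\cdot)$, of degrees $k$ and $j$. In the $L^2$ norm of the unit ball, $\|W\|\geq ch^j$. Also $\|P\|\|W\|\leq C\|PW\|$, since the degrees are bounded. Hence
$$h^j\|P\|\leq C\big(h^{-n/2}\|wf\|_{L^2(D_{s+\ell/2})}+h^{k+1}+h^{j+1}\|P\|\big).$$
For small $c$ the last term is absorbed. We have $|\p^\gamma f(y)|\leq Ch^{-|\gamma|}\|P\|$ for $|\gamma|\leq k$. It remains to take $h=c\ell r^\eta$, with $\eta>0$ small and then $k$ large.
\end{proof}

With $w=1$, the lemma shows that $\I^\alpha$ is stable under differentiation. It also allows us to divide by $w$ in $\I^\alpha$.

We now expand $J$ to first order. Define
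\begin{gather*}
K=J[1]-I,\qquad F_j=J[y_j]-x_jJ[1],\qquad F(x,\xi)=\sum_jF_j(x)\xi_j,\\
\mathcal F=F(x,\p),\qquad Ru=J(\chi u)-(I+K+\mathcal F)u.
\end{gather*}
By \eqref{gauge}, we have $K_{aa}=0$ and $\tr F_{11}=0$, where $F_{ab}$ denotes a block of $F$. The operator $R$ annihilates affine functions.

\begin{lem}\label{moments}
We have $F\in\I^1$, and $Ru\in\I^2$ for every smooth $u$.
\end{lem}
\begin{proof}
These functions are smooth, and they vanish in $\{d\leq0\}$ by \eqref{known}. The required bounds are trivial if $r\geq c\ell$, so let $r<c\ell$.

Cover $D_s$ by non-overlapping cubes $\mathcal C$ of side $r$ that meet it. They lie in $D_{s+\ell}\cup\{d\leq0\}$. By the definition of $r$, the values of $J(\chi v)$ on $\mathcal C$ depend only on the values of $v$ on the $2r$-neighborhood $\mathcal C^*$ of $\mathcal C$. As $J$ is bounded,
$$\|J(\chi v)\|_{L^2(\mathcal C)}\leq C|\mathcal C|^{1/2}\sup_{\mathcal C^*}|v|.$$
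If $z$ is the center of $\mathcal C$, then $F_j=J[y_j-z_j]-(x_j-z_j)J[1]$. Thus $\|F_j\|_{L^2(\mathcal C)}\leq Cr|\mathcal C|^{1/2}$. Subtracting from $u$ its first order Taylor polynomial at $z$, we obtain in the same way $\|Ru\|_{L^2(\mathcal C)}\leq Cr^2|\mathcal C|^{1/2}$. We sum the squares over the cubes and apply Lemma \ref{division}.
\end{proof}

The next lemma is the quadratic gain. It is the only place where (C) is used.

\begin{lem}\label{quadratic}
We have $\tilde p_a-p_a\in\I^2$ for all $a$.
\end{lem}
\begin{proof}
We write $\equiv$ for equality modulo $\I^2$. By \eqref{J} and \eqref{cone}, $\tilde AJ(\chi u)=J(\chi Au)$ near $0$. Hence
$$\tilde A(I+K+\mathcal F)u-(I+K+\mathcal F)Au=RAu-\tilde ARu\in\I^2.$$
Taking for $u$ the monomials of degree at most three, we get
\begin{equation}\label{comm0}
\tilde A(I+K+\mathcal F)\equiv(I+K+\mathcal F)A.
\end{equation}
Write $A=-p(x,\p)+q(x,\p)+c(x)$, where $p=\diag(p_aI)$ and $q$ is linear in $\xi$.

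\emph{Step 1: reduction to a commutator.} For $a\neq b$, the polynomial $\tilde p_a-p_b$ is non-zero at $x=0$. Multiplication by it is thus injective, uniformly for $x$ near $0$. The terms of order three in \eqref{comm0} give $(\tilde p_a-p_b)F_{ab}\equiv0$, so $F_{ab}\equiv0$. The terms of order two give $(\tilde p_a-p_b)K_{ab}\in\I^1$, so $K\in\I^1$. Then \eqref{comm0} shows that $\tilde A-A\in\I^1$. Since $\I^1\I^1\subset\I^2$, it becomes
\begin{equation}\label{comm}
\tilde A-A\equiv[K+\mathcal F,A].
\end{equation}
With $H_{p_a}=\p_\xi p_a\cdot\p_x-\p_xp_a\cdot\p_\xi$, the terms of order two in \eqref{comm} are
\begin{align}
(p_a-\tilde p_a)I&\equiv H_{p_a}F_{aa}+[F_{aa},q_{aa}],\label{diagonal}\\
(p_a-p_b)K_{ab}&\equiv q_{ab}F_{bb}-F_{aa}q_{ab},\qquad a\neq b.\label{off}
\end{align}

\emph{Step 2: each block of $F$ is scalar.} Write $F_{aa}=v_aI+F_a^0$ with $\tr F_a^0=0$. Recall that $v_1=0$. The trace-free part of \eqref{diagonal} is
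$$H_{p_a}F_a^0+[F_a^0,q_{aa}]\equiv0.$$
This is a linear ordinary differential equation along the integral curves of $H_{p_a}$. Follow such a curve backwards from $(x,\xi)$, with $x\in D_s$ and $\xi$ close to $\nu$. Both $d$ and $\psi$ decrease at a rate bounded from below. So the curve stays over $D_s$ until, after a time $O(s)$, it reaches $\{d=0\}$, where $F_a^0=0$. Gronwall's inequality gives the bounds \eqref{ideal} for $F_a^0(x,\xi)$ with $\alpha=2$. As $F_a^0$ is linear in $\xi$, we conclude that $F_a^0\equiv0$.

\emph{Step 3: the coupling ties the blocks together.} Let $a\neq b$. By (V), the form $g_a-g_b$ is not a product of two real linear forms. Neither is $p_a-p_b$, as it has the same rank and the opposite signature. Such products form a closed cone. By compactness, for $x$ near $0$, all $\lambda\in\R$ and all linear forms $l,l'$,
$$|\lambda|+|l||l'|\leq C|\lambda(p_a-p_b)(x,\cdot)-ll'|.$$
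By Step 2, \eqref{off} reads $(p_a-p_b)K_{ab}\equiv(v_b-v_a)q_{ab}$. We apply the last inequality to each entry. It shows that $K\equiv0$, and that the product of any coefficient of $v_a-v_b$ with any coefficient of $q_{ab}$ is in $\I^2$.

If $m=0$, then $q_{ab}=\tilde q_{ab}=0$ for all $a\neq b$. In that case the terms of order one in \eqref{comm} give $(v_a-v_b)c_{ab}\equiv0$.

For either value of $m$, Lemma \ref{division} now yields $v_a\equiv v_b$ whenever $a$ and $b$ are joined in the graph of (C) at $0$. The graph is connected and $v_1=0$, so $F\equiv0$. The lemma follows from \eqref{diagonal}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
There are $C$ and $L$ such that, for all $s$ and $\ell$,
\begin{equation}\label{iterate}
r(s)\leq C\ell^{-L}r(s+\ell)^{3/2}.
\end{equation}
Indeed, if $r(s+\ell/2)\leq\kappa\ell/2$, this follows from Lemmas \ref{transport} and \ref{quadratic}. Otherwise $r(s)\leq r(s+\ell/2)\leq(\kappa\ell/2)^{-1/2}r(s+\ell)^{3/2}$.

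Put $r_k=r(s+2^{-k}s)$, so that $r_{k+1}\leq C(2^{k+1}/s)^Lr_k^{3/2}$ by \eqref{iterate}. Let $\epsilon=C^{-2}(s/8)^{2L}$. By \eqref{flat}, we can fix $s>0$ such that $r_0\leq\epsilon$. Induction gives $r_k\leq\epsilon4^{-kL}$, and therefore $r(s)=0$.

It follows that all elements of $\I^1$ vanish on the neighborhood $D_{s/2}\cup\{d\leq0\}$ of $0$. This applies to $K$, $F$ and $Ru$. Together with \eqref{cone}, we obtain $Ju=u$ in a fixed neighborhood of $0$, for all smooth $u$ and then for all $u$. Thus $0\in\G$.\qed

\section{Global recovery}\label{s4}

\begin{Thm}\label{global}
Assume (V) and (C). If there is a transformation operator, then $A$ and $\tilde A$ are equivalent.
\end{Thm}
\begin{proof}
The set $\G$ is open and non-empty, and $M^\circ$ is connected. If $\G\neq M^\circ$, there would be a coordinate ball $B\subset\G$ with $\overline B\subset M^\circ$ and $\p B\not\subset\G$. This contradicts Theorem \ref{local}. So $\Psi$ is an injective local isometry from $M^\circ$ into $\tilde M^\circ$, and all the required identities were noted after \eqref{loc}.

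It remains to see that the image of $\Psi$ is closed in $\tilde M^\circ$. Let $\Psi(y_k)\to x\in\tilde M^\circ$, and assume that $y_k\to y\in M$. Choose a test function $f$ with $f(x)\neq0$. By \eqref{loc},
$$|(J^{-1}f)(y)|=\lim_{k\to\infty}|f(\Psi(y_k))|\neq0.$$
As $J^{-1}f$ vanishes on $\p M$, we have $y\in M^\circ$ and $x=\Psi(y)$.
\end{proof}

Theorem \ref{t1} follows, with $J\phi_k=\tilde\phi_k$.

Consider next two systems that coincide near $\gamma\subset\p M$ and have the same boundary spectral data on $\gamma$. Near a point of $\gamma$, the difference $w=\phi_k-\tilde\phi_k$ solves $(A-\lambda_k)w=0$ and has zero Cauchy data. Extend $w$ by zero across $\gamma$ and apply Theorem \ref{uc} to $\cos(t\sqrt{\lambda_k})w$. It shows that $w=0$ in a half-ball $U$ independent of $k$. So Theorem \ref{t1} applies.

\section{Recovery from the source-to-solution map}

We prove Theorem \ref{t2} by constructing a transformation operator. The argument is a standard one, based on Blagoveshchenskii's identity; compare \cite{KKL,BL}. Put $T_0=T/2$. The function $w(t,s)=\langle u^f(t),u^h(s)\rangle$ vanishes near $t=0$ and near $s=0$, and
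$$(\p_t^2-\p_s^2)w=\langle f(t),u^h(s)\rangle-\langle u^f(t),h(s)\rangle.$$
The right-hand side is determined by $\Lambda(A,U,T)$, and so is $w(T_0,T_0)$.

Let $X_\epsilon$ be the space of $f\in\mathcal C_0^\infty((\epsilon,T-\epsilon)\times U;E)$ that are odd about $t=T_0$. For such $f$,
\begin{equation}\label{duhamel}
u^f(T_0)=\frac12\int_\R\frac{\sin((T_0-t)\sqrt A)}{\sqrt A}f(t)\,dt.
\end{equation}
Fix $\epsilon>0$ with $T_0-\epsilon>\dist(x,U)$ on both manifolds. Suppose that $v$ is orthogonal to $u^f(T_0)$ for all $f\in X_\epsilon$. Then the wave $A^{-1/2}\sin(t\sqrt A)v$, being odd in $t$, vanishes in $U$ for $|t|<T_0-\epsilon$. Lemma \ref{speeds} gives $v=0$. So these states are dense, and the same holds for $\tilde A$.

Consequently $Ju^f(T_0)=\tilde u^f(T_0)$, $f\in X_0$, defines a unitary operator. Since the data agree, $Ju=u$ in $U$ for these states, and hence for all $u$. For $f\in X_\epsilon$ and $|s|<\epsilon$, \eqref{duhamel} gives
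$$\cos(s\sqrt A)u^f(T_0)=u^{f_s}(T_0),\qquad f_s=\tfrac12\big(f(\cdot+s)+f(\cdot-s)\big)\in X_0.$$
Thus $J\cos(s\sqrt A)=\cos(s\sqrt{\tilde A})J$ for $|s|<\epsilon$. Taking second derivatives at $s=0$, we get $JA=\tilde AJ$. Theorem \ref{global} completes the proof.\qed

\section{A counterexample}

We prove Theorem \ref{t3}. Let $M=(\R/2\pi\mathbb Z)^n$, with coordinates $(x_1,x')$, and let $E=\mathbb C\oplus\mathbb C$. Put
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\rho=I+\tfrac12\sin(x_1)\sigma_3=\diag(\rho_1,\rho_2).$$
We choose the fibre metric so that the $L^2$ product is $\int\langle\rho u,v\rangle\,dx$. For a real, odd, $2\pi$-periodic function $\omega(x_1)$, define
$$D_\omega=\rho^{-1}(-i\p_{x_1}+\omega\sigma_1),\qquad A_\omega=D_\omega^2-\Delta_{x'}.$$
This is a two-velocity system with $p_a=\rho_a^{-2}\xi_1^2+|\xi'|^2$. The metrics agree on the tori $\{x_1=\mathrm{const}\}$. The principal symbol of the coupling is $\rho_1^{-1}(\rho_1^{-1}+\rho_2^{-1})\,\omega\,\xi_1$.

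A function $e^{ikx_1}v(x_1)$ solves $D_\omega u=ku$ exactly when
$$v'=i\big(\tfrac k2\sin(x_1)\sigma_3-\omega\sigma_1\big)v.$$
The matrix on the right is odd, periodic and skew-Hermitian. Hence every solution is even, so $v(\pi)=v(-\pi)$ and $v$ is periodic. The eigenvalues of $D_\omega$ on the circle are therefore the integers, each with multiplicity two.

Let $v,w$ be two solutions with the same $k$. Then $\langle v,w\rangle$ is constant and $\sin(x_1)\langle\sigma_3v,w\rangle$ is odd. Thus
$$\int_{-\pi}^\pi\langle\rho v,w\rangle\,dx_1=2\pi\langle v(0),w(0)\rangle.$$
Let $v_{k,1}$ and $v_{k,2}$ be the solutions whose values at $0$ form the standard basis of $\mathbb C^2$. The functions
$$(2\pi)^{-n/2}e^{i(kx_1+k'\cdot x')}v_{k,j}(x_1),\qquad(k,k')\in\mathbb Z^n,\quad j=1,2,$$
form an orthonormal basis of eigenfunctions of $A_\omega$, with eigenvalues $k^2+|k'|^2$. Their restrictions to $U=\{|x_1|<1\}$ depend only on the restriction of $\omega$ to $(-1,1)$.

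Take $\omega=\sin x_1$ and $\tilde\omega=(1+\varphi)\sin x_1$, where $\varphi\geq0$ is smooth, even, periodic, zero on $(-1,1)$ and not identically zero. Both systems satisfy (C) with $m=1$, and they have the same spectral data on $U$. In an equivalence between them, $\Psi$ would be an isometry of $g_1$ fixing $U$, hence the identity. Then $G$ would preserve the norm of the symbol of the coupling, and $|\omega|=|\tilde\omega|$. This is false.\qed

\medskip
Taking instead $\omega=0$ and $\tilde\omega=\varphi\sin x_1$, we obtain a coupled system with the same data as an uncoupled one.

\appendix
\section{Proofs of classical results on wave equations}

We first recall how Theorem \ref{uc} follows from the scalar Carleman estimate. A $\mathcal C^{1,1}$ function lies above a quadratic polynomial with the same value and gradient at $P$, so we may take $\Phi$ smooth. Suppose that $d\Phi(P)$ is non-characteristic for all the operators $\Box_a=\p_t^2-\Delta_{g_a}$.

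Tataru's estimate \cite{T}, in the form given in \cite[Theorem 2.1]{HLLO}, states that for $w$ supported near $P$ and large $\tau$,
$$\|Q_\tau w\|_{1,\tau}\leq C\tau^{-1/2}\|Q_\tau\Box_aw\|_{L^2}+Ce^{-c\tau}\|e^{\tau\varphi}w\|_{1,\tau},\qquad Q_\tau=e^{-\epsilon D_t^2/2\tau}e^{\tau\varphi}.$$
Here $\|w\|_{1,\tau}^2=\tau^2\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2$, and $\varphi$ is a quadratic weight obtained by convexifying $\Phi$. Every sufficiently strong convexification is admissible, so one $\varphi$ serves for all $a$.

The coefficients of $A$ do not depend on $t$. The lower order terms are therefore bounded by $C\|Q_\tau w\|_{1,\tau}$, and they are absorbed after summing over the components. This is the argument of \cite{EINT} and of \cite[Proposition 2.2]{HLLO}. The latter is stated for conformal metrics, but its proof does not use this. The resulting estimate for $\p_t^2+A$ gives $u=0$ near $P$ as in the scalar case, which contradicts $P\in\supp u$.

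\begin{proof}[Proof of Lemma \ref{speeds}]
Part (i) is the usual energy estimate on backward cones. For (ii), mollification in $t$ and elliptic regularity allow us to assume that $u$ is smooth.

Suppose that $(t_0,x_0)\in\supp u$ and $|t_0|+\dist(x_0,O)<\tau$. Join $x_0$ to a point of $O$ by a smooth embedded path in $M^\circ$ of length $l<\tau-|t_0|$. Fix $\epsilon>0$ with $|t_0|+\epsilon+(1+\epsilon)l<\tau$. Use tubular coordinates $(\sigma,z)$ around a slight extension of the path, where $\sigma$ is arc length from $x_0$. Take a tube $\{-\varrho\leq\sigma\leq l,\ |z|\leq\varrho\}$ so thin that $|\p_\sigma|_g<1+\epsilon$ on it and its end $\sigma=l$ lies in $O$. On the part of $\supp u$ over this tube, minimize
$$\Theta=(t^2+\epsilon^2)^{1/2}-(1+\epsilon)\sigma+L\big(|z|^2+\min(\sigma,0)^2\big).$$
At $(t_0,x_0)$ we have $\Theta\leq|t_0|+\epsilon$. For large $L$, the minimum is therefore attained at a point with $|t|<\tau$ in the interior of the tube. At that point $|\p_t\Theta|<1<|\p_x\Theta|_g$. Since $p_a(x,\xi)\geq|\xi|_g^2$ for all $a$, this contradicts Theorem \ref{uc}.
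\end{proof}

\end{document}
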